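\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Oi}{\Omega_\infty}
\newcommand{\Ei}{E_\infty}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Ends of elliptic Weingarten surfaces]{Asymptotic behavior of elliptic Weingarten surfaces along embedded annular ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every end of a properly embedded surface of finite topology in $\R^3$ satisfying an elliptic Weingarten equation $H=f(H^2-K)$, $f(0)\ne0$, converges exponentially to a rotational unduloid. This extends a theorem of Korevaar, Kusner and Solomon on constant mean curvature surfaces to the whole elliptic class. We assume neither uniform ellipticity, nor a curvature bound, nor a variational structure. The proof follows the scheme of Han, Li and Teixeira for the $\sigma_k$-Yamabe equation: asymptotic symmetry first, then an approximate first integral for the rotational average. Here the first integral is a period of Bryant's quadratic differential.
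\end{abstract}
\maketitle

\section{Description of the results}

Building on work of Meeks \cite{M}, Korevaar, Kusner and Solomon described embedded surfaces of constant mean curvature at infinity.

\begin{thmA}[\cite{KKS}]
A properly embedded annular end of nonzero constant mean curvature in $\R^3$ converges exponentially to a Delaunay unduloid.
\end{thmA}

Their proof uses the flux formula to bound area and curvature and to keep the necks from pinching. We study the same question for
\begin{equation}\label{eq}
H=f(H^2-K),\qquad f\in C^\infty([0,\infty)),\quad 4sf'(s)^2<1,\quad f(0)\neq0 ,
\end{equation}
where in general no flux formula is available. We normalize $f(0)=1$ and put $q=\sqrt{H^2-K}$. The principal curvature $\kappa_1=f(q^2)+q$ increases with $q$, and $\kappa_2=f(q^2)-q$ decreases. Let $b=\sup_q\kappa_1\in(1,\infty]$.

We first describe the rotational solutions, which were classified in \cite{ST,FM}. We will see that the ends we study exist only if $\kappa_2(q_c)=0$ for some $q_c$. Then the cylinder of radius $r_c=1/\kappa_1(q_c)$ is a solution. Put
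\[
\phi(q)=\int_0^q2f'(s^2)\,ds,\qquad \mathcal A(q)=\sqrt q\,e^{\phi/2},\qquad \Theta(q)=\frac{\kappa_1}{\mathcal A}.
\]
Since $d\log\Theta=-\kappa_2\,d\kappa_1/(2q\kappa_1)$, the function $\Theta$ decreases from $\infty$ on $(0,q_c)$ and then increases to a limit $\Theta_\infty\le\infty$.

On a surface $r=R(t)$ the parallels have normal curvature $\kappa_p=1/(R\sqrt{1+R'^2})$, and \eqref{eq} is a second order ODE on $\{\kappa_p<b\}$. If $\kappa_p<1$, the slope becomes infinite at a positive radius. If $\kappa_p=1$, we get a unit sphere. If $\kappa_p>1$, there is a first integral
\begin{equation}\label{fi}
a=2\pi R\,\mathcal A(q)=\frac{2\pi}{\Theta(q)\sqrt{1+R'^2}} .
\end{equation}
When $a\Theta_\infty>2\pi$, the solution is periodic or constant, and we call it an \emph{unduloid}. When $a\Theta_\infty\le2\pi$, it is a \emph{singular piece}: it lives on a bounded interval, rises and then falls, and $q\to\infty$ at both ends. Spheres, unduloids and singular pieces all have a \emph{bulge}, where $R'=0$, $K\ge0$ and $R\ge r_c$.

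Rosenberg and Sa Earp \cite{RS} extended Meeks' results to \eqref{eq} under further conditions on $f$. Aledo, Espinar and G\'alvez removed these conditions.

\begin{thmB}[\cite{AEG}]
Every end of a properly embedded solution of \eqref{eq} with finite topology is contained in a solid cylinder.
\end{thmB}

Convergence of the ends was proved in \cite{RS} for linear equations $c_1H+c_2K=1$ with $c_1,c_2>0$. Benedetti \cite{Be} records the question as open for all other equations, including the remaining elliptic linear ones. For uniformly elliptic equations with $f(0)=0$, embedded ends of finite total curvature were recently described in \cite{BGLZ}. We answer the question for every equation \eqref{eq}.

\begin{theorem}\label{main}
Let $\Sigma\cong\mathbb S^1\times[0,\infty)$ be a smooth, properly embedded solution of \eqref{eq} contained in a solid cylinder. Then there are an unduloid $r=R(t)$, with axis parallel to the cylinder, and $\beta>0$ such that, outside a compact set, $\Sigma$ is a graph $r=u(\theta,t)$ with
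\[
|\partial^k(u-R)|\le C_ke^{-\beta t}\qquad\text{for all }k\ge0 .
\]
\end{theorem}

\begin{corollary}
A properly embedded solution of \eqref{eq} with finite topology has bounded curvature, and each of its ends converges exponentially to an unduloid.
\end{corollary}

Our model is the work of Han, Li and Teixeira \cite{HLT} on isolated singularities of the $\sigma_k$-Yamabe equation. They start from asymptotic radial symmetry, turn a Pohozaev identity into an approximate first integral for the radial average, and conclude with the following result. We state it for exponentially small errors.

\begin{thmC}[{\cite[Theorem 3]{HLT}}]
Let $G$ be locally Lipschitz, and let $y$ be bounded in $C^1[0,\infty)$ with $y''=G(y',y)+O(e^{-ct})$. Suppose that a sequence of translates of $y$ converges in $C^1_{loc}$ to a periodic solution $\psi$ of $\psi''=G(\psi',\psi)$ with minimum $\psi_0$. Let $I$ be continuous, with $I(\psi',\psi)=0$ and $I(y',y)=O(e^{-ct})$. Assume that for some $l>0$, near $(0,\psi_0)$,
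\begin{itemize}
\item $|I(0,z)|\ge c|z-\psi_0|^l$ if $\psi$ is not constant;
\item $I(x,z)\ge c(|x|^l+|z-\psi_0|^l)$ if $\psi$ is constant.
\end{itemize}
Then $y$ converges exponentially in $C^1$ to a translate of $\psi$.
\end{thmC}

Two inputs of \cite{HLT} have to be replaced. For the Pohozaev identity we use a period of Bryant's differential \cite{Br}. It is exactly conserved, it equals \eqref{fi} on rotational surfaces, and it will exclude limits made of spheres or singular pieces. The other input, asymptotic symmetry, takes most of the work, because it must be proved without area or curvature estimates. Let $\Omega$ be the solid bounded by $\Sigma$, and take the cylinder vertical.

\begin{theorem}\label{sym}
There is a vertical line $L$ with the following property. For every $\delta>0$ there is $T$ such that, for each vertical plane $\Pi$ at distance at least $\delta$ from $L$, reflection in $\Pi$ maps the part of $\Omega\cap\{t>T\}$ on the far side of $\Pi$ into $\overline\Omega$.
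\end{theorem}

Section 2 collects preliminary facts. Section 3 deduces Theorem \ref{main} from Theorem \ref{sym}. Section 4 proves Theorem \ref{sym} from a substitute for the strong maximum principle, which is established in Section 5. Two regularity lemmas are proved in the appendix.

\section{Preliminary properties of the end}

Let $t=x_3\to+\infty$ along $\Sigma$, let $N$ be the unit normal, and let $S=-dN$. Equation \eqref{eq} reads $\F(S)=0$, where $\F=H-f(H^2-K)$. The function $\F$ is smooth on symmetric matrices and uniformly elliptic on bounded sets. We have $\F(0)<0$, and $\F(S)>0$ if $S$ has an eigenvalue $\ge b$.

After a translation, $\Sigma$ divides $\{t>0\}$ into an open set $\Omega$ inside the cylinder and an open set $E$. Touching $\Omega$ from outside by surfaces $r=\rho+\eta(t-t_0)^2$ with $\eta$ small shows that $N$ points into $\Omega$.

Given $t_j\to\infty$, let $\Sigma_j,\Omega_j,E_j$ be the translates by $-t_je_3$. A \emph{limit} is a pair $(\Oi,\Ei)$ of local Hausdorff limits of $\overline{\Omega_j}$ and $\overline{E_j}$. These two sets cover $\R^3$. The comparison principle passes to limits in the following form, where $U$ is a smooth domain and $S_U$ is computed with the inner normal.

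\begin{quote}
(MP) If $\Oi\subset\overline U$ near a point of $\Oi\cap\partial U$, then $\F(S_U)\le0$ there. If $\Ei\cap U=\emptyset$ near a point of $\Ei\cap\partial U$, then $\F(S_U)\ge0$ there. In both cases, if $\partial U$ is a solution, the touching set is open in $\partial U$.
\end{quote}

The last sentence follows from Hopf's barrier, since $\partial U$ is smooth. Inside any open set $O$, (MP) also holds for limits of unions of components of $\Omega_j\cap O$ or $E_j\cap O$. We also use Savin's theorem \cite{S}: graphical solutions that converge uniformly to a smooth solution converge smoothly.

Now we check that $q_c$ exists. Otherwise $K>0$, so the unbounded component of $\Omega$ is convex and contains a vertical half-cylinder. Inflate the surfaces $r=\rho-\eta(t-t_0)^2$ from inside until they touch $\Sigma$, and let $\eta\to0$. This gives $\F(\operatorname{diag}(C,0))\ge0$ for some $C$, so $q_c$ exists after all.

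The next lemma is where we use that $\Sigma$ is an annulus, as Meeks did in \cite{M}.

\begin{lemma}\label{link}
A closed curve in $\overline\Omega$ and a closed curve in $E$ have linking number zero.
\end{lemma}
\begin{proof}
Intersect a chain spanning the first curve with $\overline\Omega$. This shows that the curve is homologous in $\overline\Omega$ to a cycle on $\Sigma$. That cycle can be moved along $\Sigma$ above any height.
\end{proof}

Fix a \emph{base} height $t_*$ such that $\Sigma\cap\{t\ge t_*\}$ lies in a subannulus contained in $\{t>0\}$. Any two points of $\overline\Omega$ at the base can be joined in $\overline\Omega$ below a fixed height. Any two sufficiently high points can be joined above a prescribed height.

Let $\Delta$ be a compact $2$-chain at large height with $\partial\Delta\subset E$. By Lemma \ref{link}, the intersection number of $\Delta$ with a path in $\overline\Omega$ from the base to $x$ depends only on $x$. We denote it by $n_\Delta(x)$.

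For a unit vector $e$, an \emph{$e$-pair} is $(x,y)\in\Omega\times E$ with $x-y\in\R_+e$. Its \emph{offset} is $m=e\cdot(x+y)/2$. In a \emph{closed} $e$-pair we allow $(x,y)\in\overline\Omega\times\overline E$, and also $x=y\in\Sigma$ with $N\cdot e\ge0$.

\begin{lemma}\label{alex}
Let $e_3\cdot e<0$. Every closed $e$-pair above the base, with offset $m_0$, is joined to a pair with $x$ at the base by a continuum of closed $e$-pairs with $m\ge m_0$. In particular, let $x\in\Omega$, let $y\in E$ be higher than $x$, and let $\Delta$ lie strictly on the side of $y$ of their bisecting plane. Then $n_\Delta(x)=0$.
\end{lemma}
\begin{proof}
This is Alexandrov reflection with tilted planes, as in \cite{KKS}. The closed pairs with $m\ge m_0$ and $x_3\ge t_*$ form a compact set. If the first assertion fails, a nonempty open and closed subset of it misses the base. Maximize $m$ on that subset.

At a maximal pair, $\Sigma$ and its mirror image touch from one side with the same orientation. They coincide nearby, by the strong maximum principle if $x\ne y$ and by Hopf's boundary lemma if $x=y$. So the points of maximal pairs form a compact open subset of $\Sigma$, which is absurd.

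The second assertion follows because $x\cdot e\ge m_0$ along the continuum.
\end{proof}

For horizontal $\nu$, let $\alpha(\nu)$ be the upper limit of $m$ over horizontal $e$-pairs, as $e\to\nu$ and the height tends to infinity. This is the limit of the Alexandrov function of \cite{KKS}. It is bounded and upper semicontinuous. Theorem \ref{sym} says that for some $p\in\R^2$ we have $\alpha(e)\le p\cdot e$ for all $e$.

\begin{lemma}\label{grad}
On compact subsets of $\{x\cdot e>\alpha(e)\}$ and for large $j$, the surface $\Sigma_j$ is a graph in the direction $e$, and $-N\cdot e\ge c>0$.
\end{lemma}
\begin{proof}
There are no $e$-pairs in this region, so $\Sigma_j$ is a graph and $w=-N\cdot e\ge0$. With $\mathcal L=\F^{ik}\nabla_{ik}$ we have $\mathcal Lw=-\F^{ik}(S^2)_{ik}w\le0$.

We use Korevaar's method \cite{K}. Let $s=x\cdot e-\alpha(e)-\delta-(t-t_0)^2$, and suppose that $w-\ep(e^{\lambda s}-1)$ has a negative minimum on $\{s\ge0\}$. At that point $w$ and $\nabla w=Se^{T}$ are $O_\lambda(\ep)$. Hence $\kappa_2$ is small, so $q\le q_c+1$ and $\mathcal L$ is uniformly elliptic there. Also $|\nabla s|\ge1/2$. Thus $\mathcal Le^{\lambda s}>0$ if $\lambda$ is large and $\ep$ is small, a contradiction.
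\end{proof}

Consequently, if $x\in\Oi$ and $y\in\Ei$ are distinct and at the same height, then
\begin{equation}\label{refl}
e\cdot\frac{x+y}2\le\alpha(e),\qquad e=\frac{x-y}{|x-y|}.
\end{equation}
Indeed, otherwise Lemma \ref{grad} applies at $x$ and lets us approximate $(x,y)$ by horizontal pairs.

Let $\Pi_\nu=\{x\cdot\nu=\alpha(\nu)\}$, and let $x^*$ be the mirror image of $x$ in $\Pi_\nu$. We define two kinds of \emph{contact points} of a limit.
\begin{itemize}
\item A \emph{long} one is a point $x\in\Oi$ with $x\cdot\nu>\alpha(\nu)$ and $x^*\in\Ei$.
\item A \emph{short} one is a point of $\Pi_\nu$ that is an accumulation point of points $z_j\in\Sigma_j$ with $\liminf N(z_j)\cdot\nu\ge0$.
\end{itemize}
The contact points form a closed set.

Take pairs realizing $\alpha(\nu)$, raise $y$ very slightly, and apply Lemma \ref{alex}. We obtain paths in $\overline\Omega$ from these pairs to the base, which we call \emph{$\nu$-paths}. They follow continua of pairs with $e\to\nu$ and $\nu\cdot(x+y)/2\ge\alpha(\nu)-o(1)$. By \eqref{refl} and Lemma \ref{grad}, all their accumulation points in a limit are contact points. The paths can be taken to end arbitrarily high, so every limit has contact points at every height.

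\begin{lemma}\label{ode}
Suppose that over an open sector of angles and an interval $J$ of heights, the $\Sigma_j$ are graphs converging to $r=R(t)$, with $R>0$ locally Lipschitz. Then $R$ is smooth on a dense open set. Each smooth arc continues along the maximal solution of the ODE for as long as it remains over $J$.
\end{lemma}
\begin{proof}
By (MP), touching from outside gives $R''\ge-C$. So $R$ is twice differentiable almost everywhere, and $\kappa_p<b$ at those points. Near any point where $R$ is differentiable and $\kappa_p<b$, touching from inside gives $R''\le C$, so $R$ is smooth there. A smooth arc cannot end in a corner while $\kappa_p<b$, because the corner could be touched from inside with arbitrarily negative curvature.
\end{proof}

\section{Proof of Theorem \ref{main}: the first integral}

Assume Theorem \ref{sym}, with $L$ the $t$-axis. By \eqref{refl}, $r(x)\le r(y)$ whenever $x\in\Oi$ and $y\in\Ei$ have the same height. So $\Oi=\{r\le R(t)\}$ and $\Ei=\{r\ge R(t)\}$, with $R$ continuous. By Lemma \ref{grad}, $R$ is locally Lipschitz where it is positive. It cannot vanish on an interval, as we see by touching with $r=\ep+\eta(t-t_0)^2$.

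By Lemma \ref{ode}, a dense open part of each limit is a union of spheres, unduloids or singular pieces. We call these the \emph{pieces} of the limit. The convergence is smooth on them.

Let $\omega_1,\omega_2$ be the principal coframe. Bryant \cite{Br} showed (see also \cite{AEG}) that $e^{\phi}\omega_1^2+e^{-\phi}\omega_2^2$ is a smooth metric. He also showed that, for its conformal structure,
\[
Q=(\eta_1+i\eta_2)^2,\qquad \eta_1=\sqrt q\,e^{\phi/2}\omega_1,\quad \eta_2=\sqrt q\,e^{-\phi/2}\omega_2,
\]
is holomorphic. The zeros of $Q$ are the umbilics. Away from them, $\eta_1$ and $\eta_2$ are closed.

\begin{claim}
Far out on $\Sigma$ there are no umbilics, and $\eta_1,\eta_2$ are globally defined, with periods $a>0$ and $0$. Every piece of every limit has first integral $a$.
\end{claim}
\begin{proof}
Bands around bulges give infinitely many disjoint essential annuli that converge smoothly. Hence the end is conformally a punctured disc, and we write $Q=h(z)z^{-2}dz^2$. By Koebe's distortion theorem, $|dz/z|$ is bounded below on the middle curves of these annuli. So $h$ is bounded on those curves, and by the maximum principle it is bounded near $0$.

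Since $\Sigma$ is not part of a sphere, $h$ vanishes at $0$ to a finite order $k\ge0$. Far out there are therefore no umbilics. Along an essential simple loop, the principal directions make $\mp k/2$ turns relative to the tangent.

If $k=0$, then $\eta_1+i\eta_2$ is globally defined and has a nonzero period. Computing the period on parallels shows that no piece is a sphere, and gives the claim. If some piece is not a sphere, its parallels show that $k=0$. It remains to prove $k=0$ when every limit is a chain of tangent spheres.

Let $\mathcal N\subset\Sigma_j$ be the annulus between two horizontal sections of small radius $\rho$, on either side of a point of tangency. It lies in a ball of radius $2\rho$. The Gauss map sends its boundary curves to small simple loops around $\pm e_3$. By Gauss--Bonnet, $N|_{\mathcal N}$ has degree $-1$ between these loops and degree $0$ inside them.

We show that $K<0$ where $N$ is horizontal, by counting tangencies in the manner of \cite{FO}. Suppose that $K(x)\ge0$ at such a point. Then a bulge of some rotational solution can be placed in second order contact with $\mathcal N$ at $x$. For small $\rho$, its translates along $N(x)$ foliate the ball, with unit normal $\tilde N$ close to $N(x)$. The points of $\mathcal N$ where $N=\tilde N$ have total index $-1$. By \cite{Bers}, each of them has index $1-d$, where $d\ge2$ is the order of vanishing of the difference between $\mathcal N$ and the leaf. But $d\ge3$ at $x$, a contradiction.

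So $N$ maps $\sigma=\{N\cdot e_3=0\}$ diffeomorphically onto the equator, and $\sigma$ is an essential simple loop. On the annulus $\{N\cdot e_3>0\}$, the field $\nabla t$ has total index $0$, because $N$ has degree $0$ at the pole. The field is transverse to the other boundary curve. Hence $e_3$ makes no turn relative to $\sigma$. Neither does $Se_3=-\nabla(N\cdot e_3)$, which is normal to $\sigma$. As $\det S<0$, the principal directions turn by the mean of these two amounts. Thus $k=0$.
\end{proof}

\begin{claim}
$a\Theta_\infty>2\pi$.
\end{claim}
\begin{proof}
Otherwise every limit is a chain of congruent singular pieces, joined at points or circles. Let $d$ be the distance to one junction. Let $\mathcal N\subset\Sigma_j\cap\{d<\delta\}$ be the annulus between two horizontal sections on either side of it. For small $\delta$ we have $q>q_c+1$ on $\partial\mathcal N$.

Write the Gauss equation in local coordinates whose differentials are $\eta_1,\eta_2$. For $0<q\le q_c+1$ it gives
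\[
\mathcal L\log q=(\tfrac12-qf')\nabla_{11}\log q+(\tfrac12+qf')\nabla_{22}\log q=K+O(|\nabla\log q|^2).
\]
In the same range $\mathcal L(d^2)\ge c>0$. Take $M$ large and then $\delta$ small. If $q\le q_c$ somewhere in $\mathcal N$, then $\log q-Md^2$ has an interior minimum with $q\le q_c+1$. There $cM\le C+CM^2\delta^2$, which is false. So $q>q_c$, and hence $\Theta(q)<\Theta_\infty$, on $\mathcal N$.

Since $\eta_2$ is exact, the closed lines of curvature $\eta_2=0$ foliate an annulus crossing the junction. The Gauss image of each has length
\[
\oint\kappa_1\omega_1=\oint\Theta\,\eta_1<a\Theta_\infty\le2\pi ,
\]
so it lies in an open hemisphere. The poles of such hemispheres form a convex set. We can therefore choose a pole continuously, equal to $e_3$ at one end of the family and to $-e_3$ at the other.

Projection along the pole turns each line into an immersed plane curve, whose rotation index must be constant. But at the two ends we see the same circle from opposite sides, a contradiction.
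\end{proof}

So every limit is a translate of one unduloid $r=R(t)$, the convergence is smooth, and $\alpha\equiv0$. Far out, $\Sigma$ is a graph $r=u(\theta,t)$. Let $\bar u(t)$ be the average of $u$ in $\theta$.

\begin{claim}
$u-\bar u$ and all its derivatives decay exponentially.
\end{claim}
\begin{proof}
We use the rescaling argument of \cite{KMPS,HLT}. Let $D(t)$ be the supremum of $|u(\theta,s)-u(\theta',s)|$ over $s\ge t$ and all $\theta,\theta'$. By interpolation, it suffices to find $T$ with $D(t+T)\le D(t)/2$ for all large $t$.

If there is no such $T$, then after rotations and translations the odd functions $u(\theta,t)-u(-\theta,t)$, divided by suitable values of $D$, converge in $C^2_{loc}$. Their limit $w$ is a nonzero bounded solution of the linearized equation at the unduloid. Horizontal translations solve that equation, so it has the form
\[
w_{tt}+A(t)w_t+B(t)(w_{\theta\theta}+w)=0,\qquad A,B\text{ periodic},\ B>0 .
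\]
Bounded Fourier modes of order at least $2$ vanish by the maximum principle. In order $1$, tilting the axis gives the unbounded solution $t+RR'$, so the bounded solutions are constant. Hence $w=c\sin\theta$ with $c\ne0$.

It follows that for some direction $e$, all closed $e$-pairs in some high, strictly convex section of $\Omega$ have $m<0$. But if we let the tilt tend to zero in Lemma \ref{alex}, we find a closed $e$-pair with $m\ge\alpha(e)=0$ at every height.
\end{proof}

By Claim 3, $\bar u$ solves the rotational ODE up to an exponentially small error. Let $a(y',y)$ be the function \eqref{fi}. Computing the period of $\eta_1$ on horizontal sections gives
\[
a(\bar u',\bar u)=a+O(e^{-ct}).
\]
We apply Theorem C with $I=a-a(y',y)$. If the unduloid is not a cylinder, then $\Theta'\ne0$ at its neck, and we take $l=1$. If it is a cylinder, then $a(y',y)$ has a nondegenerate maximum there, and we take $l=2$. Thus $\bar u$ converges exponentially to a translate of $R$, and interpolation gives the derivative estimates. This proves Theorem \ref{main}. The corollary follows from Theorem B. \qed

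\section{Proof of Theorem \ref{sym}}

We call $p\in\R^2$, or the vertical line through it, an \emph{axis for $\nu$} if
\[
\alpha(\nu)=p\cdot\nu,\qquad \alpha(e)\le p\cdot e+C|e-\nu|^2\quad\text{for $e$ near }\nu .
\]
Lemma \ref{grad} then applies near every point of $\{x\cdot\nu\ge\alpha(\nu)\}$ off the axis. We need the following two results, whose proofs are postponed.

\begin{proposition}\label{dich}
Let $p$ be an axis for $\nu$. Then one of the following holds.
\begin{enumerate}
\item[(a)] In some limit, the contact points with heights in some interval form exactly the half in $\{x\cdot\nu\ge\alpha(\nu)\}$ of a band $B$. Here $B$ is a rotational solution $r=R(t)$ about the axis, with $R'\ge0$ and $K\ge0$.
\item[(b)] In every limit, the $\nu$-paths accumulate only on the axis.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{reg}
Let $B$ be a band of a solution with vertical axis of rotation and $K\ge0$, and let $O$ be a neighborhood of $B$. Let $\Omega_j'$ be a union of components of $\Omega_j\cap O$. If $\Omega'_j$ and its complement converge to the inner and outer sides of $B$, then $\partial\Omega_j'\to B$ smoothly, with multiplicity one.
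\end{lemma}

\begin{proof}[Case 1: alternative (a) holds for some axis]
Take $p=0$. By \eqref{refl}, $\Ei$ misses the inside of $B$. Hence $B\subset\Oi\cap\Ei$. Near the contact half of $B$, the $\Sigma_j$ are graphs converging to $B$. Split the interval of heights into a lower part $J_1$ and an upper part $J_2$.

\emph{A loop in $E_j$.} Lift $E_j$ to the universal cover of a thin shell around $B$ over $J_1$. Take the component that contains the region just outside the contact half. By (MP), its limit contains the whole lift of $B$. So this component reaches the next copy of that region. This gives a loop in $E_j$ that winds once around the shell. Span it by a chain $\Delta$ over $J_1$ lying inside the outer boundary of the shell.

Let $\Omega_j'$ be the component of $\Omega_j\cap\{t\in J_2\}$ that contains the axis. At the heights of $B$, the $\nu$-paths run close to the contact half, so they can be pushed onto the axis within $\overline{\Omega_j}$. Hence $n_\Delta=\pm1$ on $\Omega_j'$.

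\emph{Smooth convergence.} Suppose that points $x_j\in\Omega_j'$ converge to a point outside $B$. Choose $y_j\in E_j$ slightly higher than $x_j$, converging to the radial projection of that point onto $B$. Since $R'\ge0$, the bisecting plane separates $x_j$ from $\Delta$ if the shell is thin enough. Lemma \ref{alex} then gives $n_\Delta(x_j)=0$, a contradiction. So Lemma \ref{reg} applies, and $\partial\Omega_j'\to B$ smoothly.

\emph{Conclusion.} A $\nu$-path crosses a horizontal section of $\overline{\Omega_j'}$ algebraically once. By Lemma \ref{link}, every sufficiently long $e$-path therefore meets that section, for every $e$. The section converges smoothly to a round disc centered at $0$. So a pair with $x$ in the section and direction tending to $e$ has $e\cdot(x+y)/2\le o(1)$. Hence $\alpha(e)\le0$.
\end{proof}

\begin{proof}[Case 2: alternative (b) holds for every axis]
In this case each axis lies in $\Oi\cap\Ei$ for every limit.

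First we show that $\alpha$ is a support function. Let $p$ be an axis for $\nu$. By (b), pairs realizing $\alpha(\nu)$ shrink to the axis. After a small perturbation, the segment of each pair meets $\Sigma$ at a point where $N\cdot e>0$. Near that point there are $e'$-pairs for all horizontal $e'$ with $N\cdot e'>0$. Hence $\alpha(e')\ge p\cdot e'$ on an arc of directions that ends at $\nu$. So $\alpha''+\alpha\ge0$ in the viscosity sense, and $\alpha$ is the support function of a compact convex set $\mathcal H$.

Suppose that $\mathcal H$ is not a point, and let $P$ be the set of axes. The point of $\mathcal H$ farthest from any given point is an axis. So the directions that have an axis are dense, and $\overline P$ contains all extreme points of $\mathcal H$. The \emph{lens} over a segment is the region between the two minor arcs of radius $r_c$ that join its ends.

\begin{claim}
Points of $P$ are at distance at most $2r_c$ from each other. The projection of $\Ei$ misses every open lens and every open triangle with vertices in $P$.
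\end{claim}

Let $p_1,p_2\in P$, and let $T$ be the open vertical strip between their axes. Close up the corresponding paths, far above and far below, to a loop in $\overline{\Omega_j}$. Span this loop by a chain $T_j$ inside the cylinder that converges locally to $\overline T$. For $x\in E_j$, let $k_{12}(x)$ be the intersection number of $T_j$ with a path in $E_j$ from outside the cylinder to $x$. It is well defined by Lemma \ref{link}.

Let $n$ be a unit normal of $T$. The limit of $\{k_{12}\neq0\}$ lies in the cylinder and satisfies (MP) away from the plane of $T$. If it had a point off that plane, maximizing $\pm x\cdot n-\eta t^2$ would contradict $\F(0)<0$. So this limit lies in the plane.

Now $k_{12}$ jumps across $T_j$. Near a point of $T$, each local component of $E_j$ therefore has $k_{12}\ne0$ on at least one side of $T_j$. Group the components according to that side. The limit of each group lies in a closed half-space, so by (MP) it does not touch $T$. Thus $\Ei\cap T=\emptyset$.

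Next, inflate from $T$ cylindrical arcs of radius larger than $r_c$, whose chords lie inside $T$, pulled back by $\eta(t-t_0)^2$. By (MP) they never touch $\Ei$. This gives the assertion on lenses. If $|p_1-p_2|>2r_c$, it gives a solid cylinder of radius larger than $r_c$ that misses $\Ei$. Inflating that cylinder contradicts (MP).

Finally, $k_{12}+k_{23}+k_{31}=\pm1$ at exterior points over the triangle $p_1p_2p_3$. So there are no such points in the limit, and the claim is proved.

Let $G$ be the union of $\mathcal H$ and the closed lenses over the edges of $\mathcal H$. By the claim, $\Ei$ misses $\operatorname{int}G\times\R$. Let $Z$ be the union of the projections of all the sets $\Oi$. It is compact, and we show that $Z\subset G$.

Let $x\in Z\setminus\mathcal H$, and let $z$ be its nearest point in $\mathcal H$. By \eqref{refl}, the segment $[z,x)$ misses $\Ei$ at the relevant height, so it lies in the interior of $Z$. In particular, $Z$ misses the ray $p+\R_+\nu$ whenever $p$ is an axis for $\nu$. Every normal ray from an extreme point is a limit of such rays. Hence $z$ is interior to an edge. So $Z\setminus\mathcal H$ lies in the \emph{open} half-strips over the edges.

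Suppose that $Z$ goes beyond the lens in one of these half-strips. Translate the outer arc of the lens outward to its last contact with $Z$. By (MP), the whole translated arc lies in $Z$. This includes its ends, which are on the sides of the half-strip, a contradiction.

Thus every limit has $\Oi=G\times\R$, and $\Ei$ is the closure of its complement. By (MP), $\partial G$ has curvature $1/r_c$ in the viscosity sense. So $G$ is convex, and it is a disc. By Lemma \ref{reg}, the $\Sigma_j$ converge smoothly to a fixed round cylinder. Then $\alpha$ is the support function of its center, and $\mathcal H$ is a point after all.
\end{proof}

\section{Proof of Proposition \ref{dich}}

Take $p=0$ and cylindrical coordinates in which $\nu$ has angle $\pi/2$. For $x\in\overline{\Omega_j}$ and $y\in\overline{E_j}$ at the same height, put
\[
\ell=\theta(x)-\theta(y),\qquad \mu=\tfrac12(\theta(x)+\theta(y)).
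\]
The pair $(x,y)$ has offset $(r(x)^2-r(y)^2)/(2|x-y|)$. Its direction differs from $\nu$ by $O(|\mu|+|r(x)-r(y)|/\ell)$. Let $x_0$ be a contact point off the axis, with $0\le\theta(x_0)<\pi$. Near $(x_0,x_0^*)$ the definition of an axis gives
\begin{equation}\label{soft}
r(x)-r(y)\le\ell\,(C_0\mu^2+o(1))\qquad\text{if }\ |r(x)-r(y)|\le\ep_0\ell .
\end{equation}
Closed pairs are allowed here, because $N(x)$ is not vertical. The angle $\pi$ is treated symmetrically.

A contact point $x$ off the axis is \emph{exceptional} if $b<\infty$ and, along a subsequence, there are $z_j\in\Sigma_j$ with $z_j\to x$ and $z_j+N(z_j)/b$ converging to a point $c$ of the axis. We call $B_{1/b}(c)$ a \emph{ball of $x$}. The exceptional points form a closed set off the axis, and they have $r\le1/b<r_c$. A reader interested only in $b=\infty$ may ignore them.

By Lemma \ref{ball} in the appendix, a ball of $x$ misses $\Ei$ in a neighborhood of $x$ of locally uniform size. Conversely, suppose that a ball of radius $1/b$ centered on the axis touches $\Ei$ from inside at a contact point $x$. Then $x$ is exceptional, as we see by shrinking and translating the ball until it touches $\Sigma_j$.

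\begin{lemma}\label{prop}
Let $x_0$ be a contact point off the axis.
\begin{enumerate}
\item[(i)] If $x_0$ is long and not exceptional, then all nearby points of the horizontal circle through $x_0$ are contact points.
\item[(ii)] If $x_0$ is short and not exceptional, it is a limit of long contact points.
\item[(iii)] The conclusion of (i) also holds if $x_0$ is long, and all nearby contact points lie on a smooth surface $r=\bar r(t)$ to which all their balls are tangent.
\end{enumerate}
\end{lemma}
\begin{proof}
The idea is to double the angular variable in Hopf's argument. The finite constant $C_0$ in \eqref{soft} then bounds the curvature at the touching point. We argue by contradiction.

\emph{Step 1: the test function.} In cases (i) and (iii) we follow Bony \cite{Bo}. Suppose that a nearby point of the circle is not a contact point. Then for large $k$, one of the functions $\pm\theta-k(r-r_0)^2-k(t-t_0)^2$ has a local maximum on the contact set, at a point near $x_0$. Rename that point $x_0$.

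We obtain a smooth function $s$ with $s(x_0)=0$ and $s_\theta\neq0$, which is negative at the other nearby contact points. Evaluate it at $(r(x),\ell/2,t)$. In case (iii), add $M(r-\bar r(t))$ to $s$.

In case (ii), suppose that there is no long contact point near $x_0$. Let $z_j\to x_0$ be as in the definition, and put
\[
s=\ell-(r(x)-r(z_j))^2-(t-t(z_j))^2 .
\]

In all cases let $\psi=e^{\lambda s}-1$. Minimize
\[
W=r(y)-r(x)+2C_0\ell\mu^2-\ep\psi
\]
over the pairs in \eqref{soft} near $(x_0,x_0^*)$. The parameters are chosen in the order $M,\lambda,\ep,j$.

In cases (i) and (iii), the limit of $W+\ep\psi$ is nonnegative and vanishes only at contact points. So $W$ has an interior minimum, of value at most $o(1)$.

In case (ii), Lemma \ref{grad} for directions near $\nu$ shows that $N(z_j)\cdot\nu\to0$ and that the radial component of $N(z_j)$ stays away from $0$. Hence $W<0$ on very short chords at $z_j$. On the other hand, $W\ge0$ on the boundary of the domain:
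\begin{itemize}
\item where $\ell=0$, because $\psi\le0$;
\item where $|\mu|$ or $|r(x)-r(y)|/\ell$ is extremal, by \eqref{soft} and $\psi\le C_\lambda\ell$;
\item elsewhere, because either $\psi\le-c$, or $\ell\ge c$ and there is no contact.
\end{itemize}
So $W$ has a negative interior minimum with $\ell>0$.

In all cases the minimizers tend to $(x_0,x_0^*)$ as $j\to\infty$ and then $\ep\to0$.

\emph{Step 2: conditions at the minimum.} Both $x$ and $y$ lie on $\Sigma_j$, and $N(x)$ is uniformly away from vertical. By the first order conditions, $\Sigma_j$ is a graph $r=u(\theta,t)$ near $x$ and a graph $r=v(-\theta,t)$ near $y$. Both have bounded gradient at these points.

Put $\tau=\ep\lambda e^{\lambda s}$, so that $\ep\psi\le\tau s$. From \eqref{soft} and the first order conditions,
\[
\mu^2+|u-v|+|Du-Dv|\le C\tau,\qquad u_\theta\to0 .
\]
The shape operator of a graph has the form $\mathcal P^T(\mathcal Z-D^2u)\mathcal P$, where $\mathcal P$ and $\mathcal Z$ are smooth in $(u,Du)$. When $u_\theta=0$, the matrix $\mathcal P$ is diagonal and $\mathcal P^T\mathcal Z\mathcal P=\kappa\,\mathsf e\otimes\mathsf e$. Here $\mathsf e$ is the horizontal unit vector and $\kappa=1/(u\sqrt{1+u_t^2})$.

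Second variations that keep $\mu$ fixed give
\begin{equation}\label{diag}
S^v\le \mathcal Q^T\big((1+\tau s_r)S^u-\lambda\tau\,\zeta\otimes\zeta\big)\mathcal Q+C\tau I,\qquad |\mathcal Q-I|\le C\tau .
\end{equation}
The vector $\zeta$ is the derivative of $s$ along such variations, and $|\zeta\cdot\mathsf e|\ge c$.

General second variations give
\begin{equation}\label{off}
\mathsf B(Y,Y)-\kappa Y_1^2\le \mathsf A(X,X)-\kappa X_1^2+C_1(X_1-Y_1)^2\qquad\text{if }X_2=Y_2 ,
\end{equation}
where the index $1$ is horizontal. The matrices $\mathsf A,\mathsf B$ differ from $S^u,S^v$ by congruences tending to $I$ and by terms tending to $0$.

\emph{Step 3: large curvature.} Consider a sequence of minimizers along which all the error terms tend to zero and $|S^u|+|S^v|\to\infty$. We show that $\kappa\to b$ and that $\mathsf e$ is asymptotically the first principal direction.

Enlarge $C_1$ and minimize over $X_1$ in \eqref{off}. This gives
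\[
\mathsf B\le\mathsf C\le\mathsf A,\qquad \mathsf C=\mathsf A-\frac{\xi\otimes\xi}{\mathsf A_{11}-\kappa+C_1},\quad \xi=\mathsf A\mathsf e-\kappa\mathsf e .
\]
One of $\mathsf A,\mathsf B$ is unbounded. So the ordering forces all three matrices to be indefinite with bounded inverses, and $\mathsf A^{-1}\le\mathsf C^{-1}\le\mathsf B^{-1}$.

The eigenvalues of the limits of $\mathsf A^{-1}$ and $\mathsf B^{-1}$ have the form $(1/\kappa_1(q),1/\kappa_2(q))$ with $q_c<q\le\infty$. Along this curve one entry strictly decreases while the other strictly increases. So the two limits are equal, and they correspond to $q=\infty$.

By the Sherman--Morrison formula,
\[
\mathsf C^{-1}-\mathsf A^{-1}=\frac{(\mathsf e-\kappa\mathsf A^{-1}\mathsf e)\otimes(\mathsf e-\kappa\mathsf A^{-1}\mathsf e)}{C_1+\kappa-\kappa^2(\mathsf A^{-1})_{11}} .
\]
The left side tends to $0$ and the denominator is bounded. Hence $\mathsf e$ is an eigenvector of the limit of $\mathsf A^{-1}$, with positive eigenvalue $\lim1/\kappa$. This eigenvalue must be $1/b$, as asserted. In particular $b<\infty$, $\kappa_2\to-\infty$, and $x_0$ is exceptional.

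\emph{Step 4: conclusion.} In cases (i) and (ii), Step 3 gives $|S^u|+|S^v|\le\Lambda$ with $\Lambda$ independent of $\lambda$. Since $\F$ is uniformly elliptic on bounded sets, \eqref{diag} gives $\F(S^v)<\F(S^u)$ for large $\lambda$. This is a contradiction.

In case (iii), the same argument disposes of any range of bounded curvature. For given $M$, Step 3 and the tangency assumption provide a threshold, independent of $\lambda$, beyond which three things hold: $M|Du-D\bar r|\le1$, the number $-\kappa_2(S^u)$ is as large as we wish, and the first principal direction is close to $\mathsf e$. Beyond the threshold, $|\zeta|$ and the constant in $|\mathcal Q-I|\le C\tau$ are bounded independently of $M$. So \eqref{diag} yields
\[
\kappa_2(S^v)\le(1+(M-C)\tau)\kappa_2(S^u)+C_M\tau,\qquad
\kappa_1(S^v)\le\kappa_1(S^u)+(C_M-c\lambda)\tau .
\]
For large $M$ and then large $\lambda$, both principal curvatures of $S^v$ are strictly smaller than those of $S^u$. This is again a contradiction.
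\end{proof}

\begin{lemma}\label{exc}
There is no interval of heights such that each height in it has contact points off the axis and all of these are exceptional.
\end{lemma}
\begin{proof}
Suppose there is one. By Baire's theorem, some small box contains contact points at all heights of a subinterval. Each of these points lies on the boundary of its own balls and outside the balls of the others. So they all lie on
\[
r=\bar r(t)=\big(b^{-2}-\operatorname{dist}(t,\mathcal C)^2\big)^{1/2},
\]
where $\mathcal C$ is the set of centers. On a smaller interval this is a cylinder or a sphere $S_0$ of radius $1/b$. Locally $S_0\subset\Oi$, the balls are tangent to $S_0$, and $\F>0$ on $S_0$.

Suppose first that long contact points occur at a dense set of these heights. By Lemma \ref{prop}(iii), an open piece of $S_0$ consists of long contact points. The limit graph then coincides with $S_0$ there, contrary to (MP).

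Otherwise, on a smaller interval all the contact points are short, say at $\theta=0$. They belong to $\Ei$. So \eqref{soft} gives $r\le\bar r(t)+C\theta^3$ on $\Oi\cap\{\theta>0,\ |r-\bar r|\le\ep_0\theta\}$. For small $\theta_1>0$, the function
\[
r-\bar r(t)-\eta\big((\theta-\theta_1)^2+(t-t_1)^2\big)
\]
therefore has a local maximum on $\Oi$ near $(\theta_1,t_1)$. For small $\eta$ this contradicts (MP).
\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}]
Suppose that some limit has a contact point off the axis that is not exceptional. If it is long, Lemma \ref{prop}(i) propagates it along its circle. The resulting arc cannot end at a long exceptional point, since a ball of that point would make the nearby points of the arc exceptional. So the whole half-circle $0\le\theta\le\pi$ consists of contact points. By Lemma \ref{prop}(ii) and closedness, the same is true if the point is short.

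By \eqref{refl}, the open disc bounded by this circle misses $\Ei$. So there is at most one such half-circle at each height, and the contact points at nearby heights stay away from the axis. By Lemma \ref{exc} and closedness, there are half-circles of contact at all nearby heights.

Their radius $R(t)$ is locally Lipschitz by Lemma \ref{grad}, and the family continues as long as $R$ stays positive. By Lemma \ref{ode} it contains a bulge. Just below the bulge we have $R'\ge0$, $K\ge0$ and $R>1/b$. At those heights there are no exceptional points, so (a) holds.

In the remaining case, all contact points off the axis are exceptional, in every limit. Two nearby exceptional points at the same height have the same $r$, since each lies outside the ball of the other. So $r$ is constant on any horizontal continuum of exceptional points.

The accumulation set of the $\nu$-paths is a union of unbounded connected closed sets. If it had a point off the axis, it would therefore contain a continuum off the axis on which the height is not constant. This contradicts Lemma \ref{exc}, so (b) holds.
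\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{reg}]
Savin's Harnack inequality concerns single-valued functions. We replace it by a topological argument, and keep the rest of his scheme \cite{S}.

Use coordinates $(\xi,z)$ over a tangent plane of $B$, with the $\xi_1$-axis horizontal and $\Omega_j'$ below. Say that $\partial\Omega_j'$ is \emph{flat at scale $r$} if, over a disc of radius $r$, it lies within $r^{5/2}$ of a quadratic polynomial $P$ that satisfies the equation at the center. For any fixed small $r$ this holds when $j$ is large.

It suffices to show that for small $r$, flatness at scale $r$ implies flatness at a fixed fraction of $r$, with $D^2P$ changing by $O(r^{1/2})$. Iterating at every point then shows that $\partial\Omega_j'$ is a single $C^{2,1/2}$ graph with uniform bounds.

Suppose that this fails along a sequence with $r\to0$. Rescale $\xi$ by $r$, and put $w=(z-P)/r^{5/2}$. Let $\overline w$ be the upper limit of the top of $\Omega_j'$, and let $\underline w\le\overline w$ be the lower limit of the bottom of its complement. These are a subsolution and a supersolution of a linear elliptic equation with constant coefficients. If they coincide, they are smooth, and their Taylor polynomial gives the required improvement. So suppose that $\overline w>c>\underline w$ at some point, which we take as the origin. Consider the rectangles
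\[
\mathcal R_1=[-30\rho,30\rho]\times[-\rho,\rho],\qquad \mathcal R_2=[-\rho,\rho]\times[-2\rho,2\rho].
\]

Take the component of $\Omega_j'\cap\{w>c\}$ over $\mathcal R_1$ that contains points converging to $(0,\overline w(0))$. Its top, extended by $c$, has a subsolution as upper limit. This subsolution equals $\overline w(0)$ at the origin, and it is at most $\overline w(0)+\eta$, where $\eta\to0$ as $\rho\to0$. If the component missed a short side of $\mathcal R_1$, comparison with the harmonic measure of that side would give a value less than $\overline w(0)$ at the origin. So for small $\rho$ there is a path $\gamma$ in $\Omega_j'\cap\{w>c\}$ joining the two short sides of $\mathcal R_1$.

In the same way, there is a path in the complement of $\Omega_j'$, in $\{w<c\}$, joining the two short sides of $\mathcal R_2$. Each end of this second path can be joined to $\{w>1\}$ within the complement, over a disc of radius $\rho/2$. Indeed, otherwise its component could be touched from above by $P$ plus a paraboloid of small curvature. The solid would then lie above the touching point. Since $K\ge0$ on $B$, the principal curvatures of $\Sigma_j$ there would be at most a small number, contrary to $\kappa_1\ge1$.

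Closing the second path in $\{w>1\}$, we obtain a loop that is linked once by $\gamma$. It lies in a ball $O'$ of radius $4\rho r$ in the original scale. In $O'\setminus\Omega_j'$ it is homologous to a cycle on $\partial\Omega_j'$, and hence to a cycle in $E_j$. Span that cycle by a chain $\Delta\subset O'$. Then $n_\Delta$ takes different values at the two ends of $\gamma$.

But each end $x$ of $\gamma$ is far from $O'$, and $O'$ contains a point $y\in E_j$ higher than $x$. Their bisecting plane separates $x$ from $O'$. By Lemma \ref{alex}, $n_\Delta=0$ at both ends, a contradiction.
\end{proof}

\begin{lemma}\label{ball}
Let $b<\infty$, and let a graph with bounded gradient satisfy $\kappa_1<b$. Then the inner tangent ball of radius $1/b$ at any point lies below the graph in a neighborhood of that point. The size of the neighborhood depends only on $b$, the gradient bound and the distance to the boundary.
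\end{lemma}
\begin{proof}
Let $v$ be the height of the graph over the tangent sphere. Then $D^2v>-C|Dv|\,I$. Work on a closed disc of radius less than $1/C$ centered at the point of tangency.

Every interior critical point of $v$ is a strict local minimum. So is every boundary point at which $Dv$ is an inner normal, since the second derivative of $v$ along the circle is positive there. By the mountain pass argument, $v$ has only one local minimum on the disc. It is the point of tangency, so $v\ge0$.
\end{proof}

\end{document}
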